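\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Hom}{\textnormal{Hom}}
\newcommand{\wh}{\widehat}

\begin{document}

\subjclass[2020]{Primary 13L05; Secondary 13B40, 11G25, 16R10, 20F10}
\title{The finite quotients of finitely generated rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm deciding whether two finitely generated commutative rings have the same finite quotients. More generally, in a variety of associative rings defined by finitely many multilinear identities, this problem is decidable exactly when all finitely generated members are finite over their centre. On the other hand, no algorithm decides whether every finite quotient of one finitely generated commutative ring is a quotient of another, nor whether two finitely generated abelian-by-nilpotent groups have the same finite quotients.
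\end{abstract}
\maketitle

\section{Introduction}

Rings are associative and unital. In the space of marked commutative rings on $n$ generators, whose Cantor-Bendixson analysis was carried out by Cornulier \cite{Cor}, the isolated points are the finite rings, and every ring $A$ is a limit of its finite quotients. Knowing these quotients up to isomorphism amounts to knowing the profinite completion $\wh A$. This is a much finer invariant than the Cantor-Bendixson rank, which it determines (Remark \ref{length}). The \textit{profinite isomorphism problem} asks for an algorithm which, given two finite presentations, tells whether the objects they define have the same finite quotients.

For groups, Bridson and Wilton proved that there is no such algorithm \cite{BW1,BW2}, and Segal recently gave one for virtually polycyclic groups \cite{Seg}. We solve the problem for commutative rings, with no restriction on the dimension, the characteristic or the singularities.

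\begin{thm}\label{main}
There is an algorithm deciding whether two finitely generated commutative rings have the same finite quotients.
\end{thm}

\begin{cor}\label{dioph}
It is decidable whether two systems of polynomial equations over $\ZZ$ have the same number of solutions in every finite commutative ring.
\end{cor}

Segal reduces his problem to the solvability of Diophantine systems over all $\ZZ_p$, which is decidable by Ax \cite{Ax}. For rings there are two further difficulties. An isomorphism between completions involves infinitely many power series. Moreover, it can match the maximal ideals in a way that comes from no algebraic map. For instance, the coordinate rings of two smooth Weierstrass curves over $\ZZ[1/n]$ have the same finite quotients if and only if the curves have the same point counts, that is, by Faltings, if and only if they are isogenous over $\QQ$.

We deal with the first difficulty by showing that isomorphism of completed local rings is defined by one computable first-order formula in all finite fields. The second then reduces to a single identity between point counts, which can be tested by the Faltings-Serre method. It matters that this is an identity, as the one-sided problem has the opposite answer.

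\begin{thm}\label{onesided}
There is a finitely generated commutative ring $B$ such that no algorithm decides, given a finitely generated commutative ring $A$, whether every finite quotient of $A$ is a quotient of $B$.
\end{thm}

Theorem \ref{main} is a special case of Theorem \ref{centre}, which covers all finitely generated rings that are finite (as modules) over their centre. This turns out to be the exact boundary. Call a variety of rings $\VV$ \textit{stable} if $\Lambda\in\VV$ implies $\Lambda[t]\in\VV$; every variety defined by multilinear identities is stable. Let $T_2(R)$ be the ring of upper triangular $2\times2$ matrices over $R$, and $U_3$ the ring of upper triangular $3\times 3$ integer matrices with constant diagonal.

\begin{thm}\label{varieties}
Let $\VV$ be a stable variety of rings defined by finitely many identities. The following are equivalent:
\begin{itemize}
\item[(i)] the profinite isomorphism problem is decidable for rings finitely presented in $\VV$;
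\item[(ii)] $\VV$ contains neither $U_3$ nor $T_2(\FF_p)$ for any prime $p$;
\item[(iii)] $\VV$ satisfies $x^Ny=yx^N$ for some $N\ge1$;
\item[(iv)] every finitely generated ring in $\VV$ is finite over its centre.
\end{itemize}
\end{thm}

Thus the problem is already undecidable for rings satisfying $[[x,y],z]=0$, although it is decidable for such rings of any given nonzero characteristic. The method also shows that Segal's theorem does not extend to abelian-by-polycyclic groups.

\begin{thm}\label{groups}
The profinite isomorphism problem is undecidable for groups finitely presented in the variety of abelian-by-(nilpotent of class $\le 2$) groups.
\end{thm}

These groups are residually finite and satisfy the maximal condition on normal subgroups \cite{Hall1,Hall2}.

\begin{rem}
The compactness argument of Section \ref{sec:formal} is modelled on the uniform approximation theorems of Becker, Denef, Lipshitz and van den Dries \cite{BDLD}, and ends with a transfer in the manner of Ax and Kochen. Chiu and Hauser \cite{CH} used uniform approximation to study the set of points of a variety with a given completed local ring. Section \ref{sec:count} assembles known tools, chiefly from \cite{Ax,Kie,Fal}. In Section \ref{sec:var}, the comparison of a homogeneous and an inhomogeneous system by counting homomorphisms is borrowed from graph theory \cite{Rob}. See \cite{KS} for the use of counter machines in varieties, and \cite{DL} for earlier undecidability results on power series solutions of linear differential equations.
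\end{rem}

\section{Formal solutions}\label{sec:formal}

Fix a finite system $F(X,U)$ of integer polynomials, where $X=(X_1,\dots,X_n)$ and $U=(U_1,\dots,U_m)$.

Let $k$ be a finite field and $W(k)$ its ring of Witt vectors. For $a\in k^n$, let $S_a$ be the completion of $W(k)[X]$ at the maximal ideal defined by $a$. If $\tilde a$ lifts $a$ and $\xi=X-\tilde a$, then $S_a=W(k)[[\xi]]$. The \textit{jet} of an element of $S_a$ is its image in $k[\xi]/(\xi)^2=k^{n+1}$; it does not depend on $\tilde a$. Say that $F$ is \textit{solvable at} $(a,b)$ if there is $u\in S_a^m$ with jet $b$ and $F(X,u)=0$. We want to express this by a formula independent of $k$.

Let $\TT$ be the theory, in the language of rings, of henselian valuation rings $V$ whose maximal ideal is generated by an element $\pi\neq0$, and in which no prime number belongs to $\pi^2V$. It is recursively axiomatized, and each $W(k)$ is a model. Let $V$ be any model, $k$ its residue field, $a\in k^n$ and $b\in(k^{n+1})^m$. Choose a lift $\tilde a\in V^n$. For $N\ge2$ and $D\ge1$, consider the following conditions.

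\begin{itemize}
\item[$\alpha_N$:] There is $u\in V[\xi]^m$, of degree $<N$ and with jet $b$, such that $F(\tilde a+\xi,u)\equiv0$ modulo $(\pi,\xi)^N$.
\item[$\beta_D$:] For some $r\le D$, there are polynomials $G_1,\dots,G_r$, $u_1,\dots,u_m$ and $c_{ji}$ of degree $\le D$ in $V[\xi,Y_1,\dots,Y_r]$ such that
$$F_j(\tilde a+\xi,u)=\sum_ic_{ji}G_i\quad\text{for all }j,$$
and such that, after reduction modulo $\pi$, we have $G(0)=0$, $\det(\partial G/\partial Y)(0)\neq0$ and $u\equiv b$ modulo $(G)+(\xi,Y)^2$.
\end{itemize}

Both are first-order conditions on $(a,b)$. Translating $\xi$ by an element of $\pi V^n$ shows that they do not depend on $\tilde a$. Clearly $\beta_D$ implies $\beta_{D+1}$, and a witness for $\alpha_{N+1}$ truncates to a witness for $\alpha_N$. If $V=W(k)$, Hensel's lemma solves $G=0$ for $Y$ in the maximal ideal of $S_a$, so that
\begin{equation}\label{sandwich}
\beta_D(a,b)\ \Longrightarrow\ F\text{ is solvable at }(a,b)\ \Longrightarrow\ \alpha_N(a,b).
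\end{equation}

We use Artin's theorem \cite[Theorem 1.10]{Art} in the following form. Let $R$ be the henselization, at a prime ideal, of a finitely generated algebra over an excellent discrete valuation ring. Then any solution in the completion of $R$ of a polynomial system over $R$ can be approximated to any order by a solution in $R$.

\begin{lem}\label{uniform}
One can compute $N$ and $D$ such that $\alpha_N$ implies $\beta_D$ in every model of $\TT$.
\end{lem}
\begin{proof}
It is enough to prove existence, since we can then enumerate the consequences of $\TT$ until such an implication appears. Suppose that no pair $(N,D)$ works. By compactness there are a model $V$, a pair $(a,b)$ satisfying no $\beta_D$, a lift $\tilde a$, and $u\in V[[\xi]]^m$ whose truncations witness all the $\alpha_N$.

The ideal $\pp=\bigcap\pi^iV$ is prime, and $V'=V/\pp$ is a discrete valuation ring with the same residue field. No prime number lies in $\pp$. So $V'$ has characteristic zero, and is therefore excellent. The image of $u$ in $V'[[\xi]]$ is an exact solution. By Artin's theorem there is a solution with jet $b$ in some \'etale neighbourhood, with trivial residue extension, of the maximal ideal $(\pi,\xi)$ of $V'[\xi]$. An \'etale algebra has a presentation $V'[\xi,Y_1,\dots,Y_r]/(G_1,\dots,G_r)$ with invertible Jacobian \cite[Tag 00U9]{St}, and we can translate $Y$ so that it vanishes at the marked point. Hence $\beta_D(a,b)$ holds in $V'$ for some $D$.

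Now $V_\pp$ is a henselian valuation ring containing $\QQ$. So it has a coefficient field, that is, a section $s:\text{Frac}(V')\to V_\pp$ of the residue map. As $\pp V_\pp=\pp$, we have $s(V')\subset V$. Thus $s:V'\to V$ is a local homomorphism inducing the identity on residue fields. Applying it to the witnesses, we get $\beta_D(a,b)$ in $V$, a contradiction.
\end{proof}

\begin{prop}\label{formal}
From $F$ one can compute a formula in the language of rings which defines, in every finite field, the set of pairs $(a,b)$ at which $F$ is solvable.
\end{prop}
\begin{proof}
Take $N$ from Lemma \ref{uniform}. By (\ref{sandwich}), we have to express that $\alpha_N$ holds in $W(k)$. Note that $\alpha_N$ only involves the ring $V/\pi^NV$.

Writing out coefficients gives a formula $\varphi_0(a,b)$ which, in any field $k$, expresses $\alpha_N$ for the ring $k[\pi]/(\pi^N)$. If all prime numbers are invertible in a model $V$, the artinian ring $V/\pi^NV$ has a coefficient field, hence is isomorphic to $k[\pi]/(\pi^N)$ compatibly with the residue maps. So the equivalence of $\alpha_N$ in $V$ with $\varphi_0$ in $k$ follows from $\TT$ and the axioms ``$p$ is invertible''. Find a proof of this. It uses these axioms for a finite set $S$ of primes, and $\varphi_0$ is correct in all characteristics outside $S$.

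For $p\in S$ and $k$ of characteristic $p$, the ring $W(k)/p^N$ is $k^N$ with operations given by the Witt polynomials. Hence $\alpha_N$ is expressed by an explicit formula $\varphi_p$. Combine $\varphi_0$ and the $\varphi_p$ by distinguishing cases on the characteristic.
\end{proof}

\section{Counting points}\label{sec:count}

\begin{lem}\label{hironaka}
Given an affine scheme $X$ of finite type over $\ZZ$, one can compute $n\ge1$ and smooth projective $\ZZ[1/n]$-schemes $X^\pm$ such that $|X(k)|=|X^+(k)|-|X^-(k)|$ for every finite field $k$ in which $n\neq0$.
\end{lem}
\begin{proof}
We use induction on the dimension of $X_\QQ$. If $X_\QQ$ is empty, take an integer $n\geq 1$ vanishing on $X$. Otherwise, by Hironaka's resolution of singularities, some smooth projective $\QQ$-scheme $P$ has a dense open subscheme isomorphic to a dense open subscheme of $(X_\QQ)_{\text{red}}$. Such data can be verified with Gr\"obner bases, hence found by enumeration. Inverting the denominators in the polynomial identities which certify them, we spread them out over some $\ZZ[1/n]$. Then $|X(k)|-|P(k)|$ is the difference between the numbers of points of the two complements. These have generic fibres of smaller dimension, and we apply induction after cutting them into affine pieces.
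\end{proof}

The next lemma is the argument of \cite[proof of Satz 5]{Fal}.

\begin{lem}\label{faltings}
Given $n,d\ge1$, one can compute a finite set $S$ of primes not dividing $n$ with the following property. Let $\rho,\rho'$ be continuous representations of $\textnormal{Gal}(\overline\QQ/\QQ)$ over $\QQ_2$, unramified at primes not dividing $n$, with $\dim\rho+\dim\rho'\le d$. If their traces agree on the Frobenius elements above $S$, then they agree everywhere.
\end{lem}
\begin{proof}
By Hermite's theorem, which is effective, we can list the Galois number fields of degree $\le2^{d^2}$ unramified at primes not dividing $n$. By Chebotarev's theorem, we can find $S$ such that every element of each of their Galois groups is a Frobenius element above $S$.

Let $E$ be the $\ZZ_2$-span of the image of $\rho\oplus\rho'$. It is an algebra, free of rank $\le d^2$. The image of the Galois group in $(E/2E)^\times$ corresponds to one of the listed fields. So the Frobenius elements above $S$ span $E/2E$, hence $E$ by Nakayama's lemma. The difference of the traces is a linear form on $E$ vanishing on them.
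\end{proof}

For a formula $\varphi$ in the language of rings, let $\varphi(k)$ be the set of tuples satisfying it in $k$. We need three results.
\begin{itemize}
\item The theory of finite fields is decidable \cite{Ax}.
\item In all large enough finite fields, $\varphi(x)$ is equivalent to one Boolean combination of formulas $\exists t\,(g(x,t)=0)$, where $t$ is a single variable and $g$ has integer coefficients \cite{Kie}.
\item The sum of the compactly supported $\ell$-adic Betti numbers of an affine variety is bounded by an explicit function of the number of variables and of the number and degrees of its equations \cite{Katz}. Cutting into affine pieces gives a computable bound for projective varieties.
\end{itemize}

\begin{prop}\label{count}
It is decidable whether two formulas $\varphi,\psi$ satisfy $|\varphi(k)|=|\psi(k)|$ for all finite fields $k$.
\end{prop}
\begin{proof}
By the first two results, we can find $q_0$ and Boolean combinations as above which are equivalent to $\varphi$ and $\psi$ when $|k|\ge q_0$. Smaller fields are checked directly.

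For each polynomial $g$ that occurs, let $\nu_g(x)$ be the number of $t$ such that $g(x,t)=0$, where we require $t=0$ if all coefficients of $g(x,\cdot)$ vanish. This counts the solutions of a quantifier-free condition, and is at most $h=\max(1,\deg_tg)$. The indicator function of $\exists t\,(g(x,t)=0)$ is
$$1-\prod_{j=1}^h\big(1-\nu_g(x)/j\big).$$
Expand and sum over $x$. We find that $|\varphi(k)|-|\psi(k)|$ is a rational linear combination of cardinalities of sets defined without quantifiers. By inclusion-exclusion and clearing denominators, we get affine schemes $X,Y$ of finite type over $\ZZ$ such that, for $|k|\ge q_0$, our equality is equivalent to the vanishing of $\delta(k)=|X(k)|-|Y(k)|$.

Fix a prime $p$. By the trace formula, $\delta(\FF_{p^r})=\sum_im_i\lambda_i^r$, with distinct nonzero $\lambda_i$ whose number has a computable bound $c$. If this vanishes for $c$ consecutive values of $r$, it vanishes for all $r\ge1$. So we can decide the question in any given characteristic.

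By Lemma \ref{hironaka}, smooth proper base change and the trace formula, we can compute $d$ and an even integer $n$ for which there are $\rho,\rho'$ as in Lemma \ref{faltings} with
$$\delta(\FF_{p^r})=\text{tr}\,\rho(\text{Frob}_p^r)-\text{tr}\,\rho'(\text{Frob}_p^r)\qquad(p\nmid n,\ r\ge1).$$
Here $\rho,\rho'$ are sums of $2$-adic cohomology groups, which need not be computed, and Frobenius elements are geometric. Test the characteristics which divide $n$ or belong to the set $S$ of Lemma \ref{faltings}. If all tests succeed, the two traces agree everywhere and $\delta$ vanishes identically.
\end{proof}

\section{Profinite completion}\label{sec:prof}

We first recall a standard lemma (compare \cite{DFPR,Lov}). It shows that Corollary \ref{dioph} follows from Theorem \ref{main}.

\begin{lem}\label{standard}
For finitely generated rings (or groups) $\Lambda,\Lambda'$, the following are equivalent: they have the same finite quotients; $\wh\Lambda\simeq\wh{\Lambda'}$; and $|\Hom(\Lambda,R)|=|\Hom(\Lambda',R)|$ for every finite $R$.
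\end{lem}
\begin{proof}
Let $\Lambda_n$ be the quotient of $\Lambda$ by the intersection of all ideals (normal subgroups) of index $\le n$; it is finite. Under the first condition, $\Lambda_n$ and $\Lambda'_n$ are quotients of each other. The isomorphisms between them form an inverse system of nonempty finite sets, which gives the second condition. The second clearly implies the third. The third implies, by induction on $|R|$, that the numbers of surjections onto $R$ agree.
\end{proof}

In the rest of this section, $\Lambda$ and $\Lambda'$ are finitely generated rings, finite over their centres $C$ and $C'$. They are given by finite presentations in a stable variety $\VV$ defined by finitely many identities, possibly the variety of all rings. For Theorem \ref{main} the next lemma is unnecessary, and one takes $s=1$.

\begin{lem}\label{present}
One can compute a presentation $C=\ZZ[X_1,\dots,X_n]/I$, generators $e_1=1,e_2,\dots,e_s$ of the $\ZZ[X]$-module $\Lambda$, defining linear relations between them, and a multiplication table.
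\end{lem}
\begin{proof}
Enumerate the consequences of the presentation until one finds elements $e_1=1,\dots,e_s$, including the ring generators, and elements $z_1,\dots,z_n$ commuting with the generators, with relations $e_ie_j=\sum_lc_{ijl}(z)e_l$ for integer polynomials $c_{ijl}$. These exist because $\Lambda$ is finite over $C$. Then $\Lambda$ is a quotient of the possibly non-associative algebra $\ZZ[X]^s$ with structure constants $c_{ijl}(X)$.

Consider the ideal of this algebra generated by the following finitely many elements: the associators of basis vectors; the relations making $e_1$ a unit element; the relations expressing the $X_ie_1$ and the $e_j$ in terms of the ring generators; the relators of $\Lambda$; and the coefficients of the identities of $\VV$ evaluated at generic elements $\sum_jt_{ij}e_j$. All vanish in $\Lambda$, the last ones by stability. The quotient by this ideal belongs to $\VV$ and is generated by elements satisfying the relators. So it is $\Lambda$.

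Membership in submodules and kernels of linear maps are computable over $\ZZ[X]$ \cite{BCM}. We get module generators of the ideal by multiplying repeatedly by the $e_i$, on both sides, until the submodule stops growing. Next compute $C$ as the kernel of $\lambda\mapsto([\lambda,e_i])_i$, add generators of it to the $z_i$, and repeat the construction. Now $\ZZ[X]\to C$ is onto, and $I$ is the annihilator of $e_1$.
\end{proof}

The ideals $J\Lambda$, with $J$ of finite index in $C$, are cofinal among the ideals of finite index. Therefore
$$\wh\Lambda=\prod_\mm\wh\Lambda_\mm,\qquad\wh\Lambda_\mm=\Lambda\otimes_C\wh C_\mm,$$
where $\mm$ ranges over the maximal ideals of $C$. By flatness, the centre of $\wh\Lambda_\mm$ is the local ring $\wh C_\mm$, which also determines its topology. So these \textit{local factors} correspond to the primitive central idempotents of $\wh\Lambda$. It follows that $\wh\Lambda\simeq\wh{\Lambda'}$ if and only if each ring occurs equally often as a local factor on both sides.

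Let $k$ be a finite field. Identify $\Hom(C,k)$ with the zero set of $I$ in $k^n$. For $a$ in this set, define the $W(k)$-algebra
$$\Lambda_a=\Lambda\otimes_{\ZZ[X]}S_a,$$
whose centre is $C_a=S_a/IS_a$. If $a$ has kernel $\mm$ and $\kappa=C/\mm$, then $\wh C_\mm$ is canonically a $W(\kappa)$-algebra, $a$ induces an embedding $\kappa\to k$, and
\begin{equation}\label{basechange}
\Lambda_a\simeq\wh\Lambda_\mm\otimes_{W(\kappa)}W(k).
\end{equation}
The \textit{type} of $a$ is the isomorphism class of the $W(k)$-algebra $\Lambda_a$. Let $m_\tau(k)$ and $m'_\tau(k)$ be the numbers of points of type $\tau$ in $\Hom(C,k)$ and $\Hom(C',k)$.

\begin{lem}\label{types}
We have $\wh\Lambda\simeq\wh{\Lambda'}$ if and only if $m_\tau(k)=m'_\tau(k)$ for all $k$ and $\tau$.
\end{lem}
\begin{proof}
By (\ref{basechange}), a local factor contributes to the list of types once for each embedding of $\kappa$ in $k$, and its total contribution depends only on its isomorphism class as a ring. This gives the direct implication.

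Conversely, we show by induction on $|k|$ that the local factors with $\kappa\simeq k$ agree on both sides, with multiplicities. By induction, the factors for which $\kappa$ is a proper subfield of $k$ make the same contribution to the two finite lists of types. Hence so do the factors with $\kappa\simeq k$. Each of these contributes exactly $[k:\FF_p]$ algebras, all isomorphic to it as rings. Forget the $W(k)$-structures and divide by $[k:\FF_p]$.
\end{proof}

\begin{lem}\label{definable}
One can compute a formula which defines, in every finite field $k$, the set of pairs $(a,a')\in\Hom(C,k)\times\Hom(C',k)$ of the same type.
\end{lem}
\begin{proof}
Write $a\to a'$ if there is a surjective $W(k)$-algebra homomorphism $\Lambda_a\to\Lambda'_{a'}$ mapping $C_a$ onto $C'_{a'}$. A surjective endomorphism of a noetherian ring is injective. So $a$ and $a'$ have the same type if and only if $a\to a'$ and $a'\to a$, and it suffices to define the relation $\to$.

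We claim that $a\to a'$ if and only if there are $u_1,\dots,u_n\in S_{a'}$ and $v_1=1,v_2,\dots,v_s\in\Lambda'_{a'}$ such that
\begin{itemize}
\item[(1)] $u$ has residue $a$, and the linear parts of the jets of the $u_i$ and of the generators of $I'$ span $k^{n'}$;
\item[(2)] the $v_j$ satisfy the linear relations and the multiplication table of the $e_j$, with $X$ replaced by $u$;
\item[(3)] every $e'_l$ is an $S_{a'}$-linear combination of the $v_j$.
\end{itemize}
Indeed, (1) says that $X\mapsto u$ defines a continuous $W(k)$-homomorphism $S_a\to C'_{a'}$ which is onto modulo $p$ and the square of the maximal ideal, or equivalently, by completeness, onto. Condition (2) says that $e_j\mapsto v_j$ extends it to $\Lambda_a$, and (3) that the extension is onto. Conversely, a surjection $C_a\to C'_{a'}$ is local, hence continuous, so every homomorphism as in the definition arises in this way.

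Write the $v_j$ as combinations of the $e'_l$ with unknown coefficients. An equality in $\Lambda'_{a'}$ says that a vector is a combination, again with unknown coefficients, of the linear relations of $\Lambda'$. Thus (2) and (3) become a system $F(X',U)=0$ over $\ZZ$, independent of $k,a,a'$, with unknowns in $S_{a'}$. Condition (1) is a first-order condition on $a$, $a'$ and the jet of the solution. Apply Proposition \ref{formal} and quantify over the jet.
\end{proof}

\begin{thm}\label{centre}
There is an algorithm deciding whether two finitely generated rings, finite over their centres and given as above, have the same finite quotients.
\end{thm}
\begin{proof}
Apply Lemma \ref{definable} to $(\Lambda,\Lambda)$, $(\Lambda',\Lambda')$ and $(\Lambda,\Lambda')$, to get formulas $\varphi_1,\varphi_2,\varphi_3$. In every finite field,
$$|\varphi_1(k)|+|\varphi_2(k)|-2|\varphi_3(k)|=\sum_\tau\big(m_\tau(k)-m'_\tau(k)\big)^2.$$
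By Lemmas \ref{standard} and \ref{types}, the rings have the same finite quotients if and only if the left-hand side vanishes for all $k$. Disjoint unions of definable sets are definable, so Proposition \ref{count} decides this.
\end{proof}

The algorithm involves unbounded enumerations, and we claim no explicit bound on its running time.

\section{Varieties of rings}\label{sec:var}

A \textit{machine} has finitely many states, including an initial state $s_0$ and a final state $s_\infty$, and two counters with values in $\mathbf{N}$. Each state $s\neq s_\infty$ carries one instruction. It is either an increment (add $1$ to counter $i$ and go to $s'$) or a test (if counter $i$ is zero go to $s'$, otherwise subtract $1$ from it and go to $s''$). Say that the machine \textit{halts} if its run from $(s_0,0,0)$ reaches $(s_\infty,0,0)$. This is undecidable \cite{Min}.

We consider three commutative rings $A$, each with two additive operators $D_1,D_2$. Here $\partial_i=\partial/\partial x_i$.
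\begin{itemize}
\item[(a)] $A=\ZZ[x_1,x_2]$ and $D_i=\partial_i$.
\item[(b)] $A=\FF_p[x_1,x_2]$ and $D_i=1-\sigma_i$, where the endomorphism $\sigma_i$ maps $x_i$ to $x_i^2$ and fixes the other variable.
\item[(c)] $A=\ZZ[\frac12,x_1,x_2,(1+x_1)^{-1},(1+x_2)^{-1}]$ and $D_i=(1+x_i)\partial_i$.
\end{itemize}
The operators extend continuously to $\wh A$. To a machine we attach the system $\Sigma$, in unknowns $f_s,g_s,h_1,h_2$, consisting of the equations
\begin{align*}
&D_i(f_{s'}-x_if_s)=0&&\text{for each increment},\\
&D_i(f_s-x_if_{s''})=0,\quad f_s-f_{s'}-x_ig_s=0&&\text{for each test},\\
&f_{s_0}-f_{s_\infty}+x_1h_1+x_2h_2=1.
\end{align*}

\begin{lem}\label{machine}
In each of the three cases, $\Sigma$ has a solution in $\wh A$ if and only if the machine does not halt.
\end{lem}
\begin{proof}
Write $\wh A=A_0\times A_1$, where $A_0$ is the product of the local factors at the maximal ideals containing $x_1$ and $x_2$. The $D_i$ respect this decomposition. For derivations this is because they kill idempotents. In case (b), a point of $\overline\FF_p^{\,2}$ is the origin if and only if its image under $\sigma_i$ is, so $\sigma_i$ fixes the idempotent of $A_0$.

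In $A_1$, the elements $x_1,x_2$ generate the unit ideal, and there is a solution with $f_s=g_s=0$.

We have $A_0=K[[x_1,x_2]]$, where $K$ is respectively $\wh\ZZ$, $\FF_p$ or $\prod_{p\neq2}\ZZ_p$. The kernel of $D_i$ on $A_0$ consists of the series not involving $x_i$. In cases (a) and (c) this holds because $K$ is torsion-free; in case (b), look at the least positive exponent of $x_i$. Write $f_s=\sum\phi(s,n_1,n_2)x_1^{n_1}x_2^{n_2}$. Then the $f_s$ extend to a solution exactly when $\phi$ takes equal values on each configuration and its successor, and $\phi(s_0,0,0)-\phi(s_\infty,0,0)=1$.

Such a function exists if and only if these two configurations lie in different connected components of the undirected graph of transitions. Every configuration has at most one successor and $(s_\infty,0,0)$ has none. So its component consists of the configurations whose run reaches it.
\end{proof}

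A \textit{linear system} $L(f)=b$ over a ring $\Gamma$ is a finite system of equations whose left-hand sides are sums of terms $\gamma f_j\gamma'$ with $\gamma,\gamma'\in\Gamma$, and whose right-hand sides lie in $\Gamma$.

\begin{lem}\label{torsor}
Let $\VV$ be a variety and $\Gamma\in\VV$ a finitely presented ring. Let $\Lambda_b$ be the ring presented in $\VV$ by adjoining to $\Gamma$ generators $f_j$ and the relations $L(f)=b$. Then $\Lambda_b$ and $\Lambda_0$ have the same finite quotients if and only if $L(f)=b$ has a solution in $\wh\Gamma$.
\end{lem}
\begin{proof}
By compactness, there is a solution in $\wh\Gamma$ if and only if there is one in every finite quotient of $\Gamma$. Suppose this holds, and let $\rho:\Lambda_0\to R$ be a surjection onto a finite ring. Choose a solution $u$ in $\rho(\Gamma)$. Replacing $\rho(f)$ by $\rho(f)+u$ defines a homomorphism $\Lambda_b\to R$. It is onto, because its image contains $\rho(\Gamma)$ and hence $u$. Subtracting a solution gives the opposite direction.

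Suppose now that there is no solution in some finite quotient $R$ of $\Gamma$. The extensions to $\Lambda_0$ of a homomorphism $\rho:\Gamma\to R$ form an additive group. Its extensions to $\Lambda_b$ form a coset of this group, or the empty set. The latter happens for the quotient map. Summing over $\rho$ gives $|\Hom(\Lambda_b,R)|<|\Hom(\Lambda_0,R)|$, and Lemma \ref{standard} applies.
\end{proof}

\begin{prop}\label{undec}
If a stable variety $\VV$ contains $U_3$ or some $T_2(\FF_p)$, then the profinite isomorphism problem is undecidable in $\VV$.
\end{prop}
\begin{proof}
Suppose that $U_3\in\VV$, and take $A$ as in (a). Let $\Gamma=A\oplus Ac$ be the subring of $U_3[x_1,x_2]$ formed by the matrices
$$a+bc=\begin{pmatrix}a&\partial_1a&b\\0&a&\partial_2a\\0&0&a\end{pmatrix}\qquad(a,b\in A).$$
It belongs to $\VV$. It is presented by generators $x_1,x_2$ and the relations saying that $c=[x_1,x_2]$ is central and $c^2=0$.

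An ideal of finite index in $\Gamma$ contains an integer $n\geq 1$ and monic polynomials $P_i(x_i)$. Multiplying $P_1$ on the left and $P_2$ on the right, we see that it contains $J\oplus Jc$, where $J=(n,P_1,P_2)\subset A$. Conversely $J^2\oplus Jc$ is an ideal of $\Gamma$ for every ideal $J$ of $A$. So $\wh\Gamma=\wh A\oplus\wh Ac$. If $f\in\wh\Gamma$ has image $\bar f$ in the quotient ring $\wh A$, then
$$fc=\bar fc,\qquad[f,x_2]=(D_1\bar f)c,\qquad[x_1,f]=(D_2\bar f)c.$$

Suppose instead that $T_2(\FF_p)\in\VV$, and take $A$ as in (b). Let $\Gamma=A\oplus Ac_1\oplus Ac_2$, with $c_ia=\sigma_i(a)c_i$ and $c_ic_j=0$. This ring is finitely presented. It belongs to $\VV$, since it embeds in $T_2(A)^2$ by
$$a+b_1c_1+b_2c_2\mapsto\left(\begin{pmatrix}a&b_i\\0&\sigma_i(a)\end{pmatrix}\right)_{i=1,2}.$$
The ideals $(J\cap\sigma_1^{-1}J\cap\sigma_2^{-1}J)\oplus Jc_1\oplus Jc_2$, with $J$ of finite index, are cofinal. So $\wh\Gamma=\wh A\oplus\wh Ac_1\oplus\wh Ac_2$, and we have
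$$fc_1=\bar fc_1,\qquad[f,c_i]=(D_i\bar f)c_i.$$

In both cases, the displayed formulas rewrite $\Sigma$ as a linear system over $\Gamma$, solvable in $\wh\Gamma$ if and only if $\Sigma$ is solvable in $\wh A$. We conclude by Lemmas \ref{machine} and \ref{torsor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{varieties}]
Theorem \ref{centre} gives (iv)$\Rightarrow$(i), and Proposition \ref{undec} gives (i)$\Rightarrow$(ii).

Assume (ii). Let $\mathcal{I}\subset\ZZ\langle x,y\rangle$ be the ideal of identities of $\VV$ in two variables. By stability it is bigraded. Identifying $x^iyx^j$ with $\lambda^i\mu^j$, its part of degree one in $y$ becomes an ideal $\mathfrak{a}$ of $\ZZ[\lambda,\mu]$.

First, $n(\lambda-\mu)\in\mathfrak{a}$ for some $n\ge1$. Otherwise $\mathcal{I}$ contains no nonzero integer multiple of $[x,y]$, hence no nonzero integer. Substituting $x=y=1$ then shows that $\mathcal{I}$ vanishes in all bidegrees $\le(1,1)$. So the surjection $\ZZ\langle x,y\rangle\to U_3$ sending $x,y$ to the matrix units $E_{12},E_{23}$ kills $\mathcal{I}$, contradicting (ii).

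Next, $(\lambda-\mu)^r\in\mathfrak{a}$ for some $r\geq 1$. Otherwise, by the Nullstellensatz, $\mathfrak{a}$ has a zero $(\alpha,\beta)$ with $\alpha\neq\beta$ in a finite field $k$. Map $x$ to $\text{diag}(\alpha,\beta)$ and $y$ to $E_{12}$ in $T_2(k)$. This kills the parts of $\mathcal{I}$ of degree $\ge1$ in $y$. It also kills the part of degree $0$, since $mx^i\in\mathcal{I}$ implies $m\in\mathfrak{a}$. Sending $t$ to a generator of $k$, we get a surjection $(\ZZ\langle x,y\rangle/\mathcal{I})[t]\to T_2(k)$, again contradicting (ii).

Put $N=n\cdot r!$. For $1\le j<r$, the integer $\binom Nj=\frac Nj\binom{N-1}{j-1}$ is divisible by $n$. Hence
$$\lambda^N-\mu^N=\sum_{j\ge1}\binom Nj\mu^{N-j}(\lambda-\mu)^j\in\mathfrak{a},$$
which is (iii).

Assume (iii). The linearization of $[x^N,y]$ is a multilinear identity with coefficients $\pm1$. By Shirshov's height theorem \cite{Shi}, a finitely generated ring satisfying such an identity is additively generated by products $w_1^{n_1}\cdots w_h^{n_h}$, where $h$ is bounded and the $w_i$ range over a finite set of words in the generators. The $w_i^N$ are central, and (iv) follows.
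\end{proof}

\section{The one-sided problem}\label{sec:one}

In this section rings are commutative. By the Davis-Putnam-Robinson-Matiyasevich theorem \cite{Mat}, we can fix $P\in\ZZ[s_0,\dots,s_n]$ such that it is undecidable, given $e\in\mathbf{N}$, whether $P$ has an integer zero with $s_0=e$. Put
$$\Delta_e=2P^2+2(s_0-e)^2-1.$$
It takes the value $-1$ at such zeros, and values $\ge1$ at all other integer points.

Let $T$ be the spectrum of $\ZZ[\frac16][a_i,b_i,(4a_i^3+27b_i^2)^{-1}]_{0\le i\le n}$, and rename the coordinates $a_i,b_i$ as $t_1,\dots,t_m$. Let $T_e$ be the open subscheme where $(e^2+2e)!$ is invertible. Let $E_i\subset\Aff^2_T$ be the curve $y^2=x^3+a_ix+b_i$. For a field $k$ with $q$ elements and $t\in T(k)$, define $s_i(t)$ by $|E_{i,t}(k)|=q-s_i(t)$. By Deuring's theorem \cite{Deu}, every integer of absolute value $<2\sqrt p$ is the trace of Frobenius of an elliptic curve over $\FF_p$. So every element of $\ZZ^{n+1}$ has the form $s(t)$ with $t\in T(\FF_p)$, for all large $p$.

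\begin{lem}\label{families}
There are integers $c,L,M$, and smooth affine $T_e$-schemes $X_e$ of relative dimension $\le M$ computable from $e$, with the following properties. If $Y$ is the disjoint union of $c$ copies of $\Aff^M_T$, then for $t\in T_e(k)$ and $q=|k|$,
$$|Y_t(k)|-|X_{e,t}(k)|=q^L\Delta_e(s(t)),\qquad|\Delta_e(s(t))|\le q^{L-1}.$$
\end{lem}
\begin{proof}
Since $|s_i(t)|\le q$, $e\le q$ and $q\ge5$, the inequality holds for some $L$ independent of $e$.

Write $G=2P^2+2s_0^2-1+2q^3+2q$ as a sum of signed monomials in $q$ and the $q-s_i$, and let $c$ be the number of positive signs. Each monomial counts the points of a product of copies of $\Aff^1_T$ and of the $E_i$. Embed these products as closed subschemes of $\Aff_T^{M_0}$, with $M_0\ge3$, by adding zero coordinates. The complement of such a product is partitioned, according to the first factor whose equation fails, into smooth affine $T$-schemes. Take the disjoint union $X$ of these pieces for the positive monomials and of the products themselves for the negative ones. Its fibres have $cq^{M_0}-G$ points.

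Over $T_e$, let $Z_e$ be the disjoint union of $(\Aff^1\setminus\{1,\dots,2e\})\times\Aff^2$, of $2e$ copies of $\Aff^2\setminus E_0$, of $2e$ copies of $\Aff^1$, and of $\Aff^1\setminus\{1,\dots,e^2\}$. Its fibres have $q^3+q+2es_0-e^2$ points. So the fibres of $X\sqcup Z_e\sqcup Z_e$ over $T_e$ have $cq^{M_0}-\Delta_e$ points. Let $X_e$ be the product of this $T_e$-scheme with $\Aff^L$, and $M=M_0+L$.
\end{proof}

We now record the parameter $t$ in the local rings. Consider the binary form
$$f=v\,u^2(u-v)^4\prod_{j=1}^m(u-t_jv)^{2^{j+2}},$$
and let $D$ be its degree. For $t\in T(\FF_p)$, put
$$J_t=\FF_p[w_1,\dots,w_{m+M},u,v]\big/\big((f_t)+(w,u,v)^{D+1}\big).$$

\begin{lem}\label{label}
If $J_t$ is a quotient of $J_{t'}$, then $t=t'$.
\end{lem}
\begin{proof}
The two rings have the same order, so they are isomorphic. Passing to associated graded rings, we get a linear change of variables taking $f_{t'}$ to a multiple of $f_t$. The linear form with exponent $2^i$ in the definition of $f_t$ is, up to a scalar, the only linear factor whose multiplicity has $i$-th binary digit $1$. So the change of variables preserves the lines spanned by $v$, $u$ and $u-v$, and is therefore scalar on the span of $u,v$. It takes $u-t'_jv$ to a multiple of $u-t_jv$, whence $t_j=t'_j$.
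\end{proof}

\begin{proof}[Proof of Theorem \ref{onesided}]
For a smooth affine $T$-scheme $X$ of pure relative dimension $d\le M$, put
$$R(X)=\mathcal{O}(X)[u,v,z_1,\dots,z_{M-d}]\big/\big((f)+(u,v)^{D+1}+(z)^{D+1}\big),$$
and extend this to disjoint unions by taking products. Let $B=R(Y)$ and $A_e=R(X_e)$.

The maximal ideals of $R(X)$ correspond to the closed points $x$ of $X$. Let $x$ lie over $t$, and let $O$ be the unramified extension of $\wh{\mathcal{O}}_{T,t}$ with residue field $\kappa(x)$. By smoothness, the local factor at $x$ is
\begin{equation}\label{factor}
O[[w_1,\dots,w_d]][u,v,z]\big/\big((f)+(u,v)^{D+1}+(z)^{D+1}\big).
\end{equation}
It is a quotient of the local factor of $B$ at any closed point of $Y_t$ of the same degree over $\kappa(t)$.

Suppose that $P$ has no integer zero with $s_0=e$. Let $t$ be a closed point of $T_e$, and $k$ an extension of $\kappa(t)$ with $q$ elements. Count the $k$-points which are defined over no smaller extension of $\kappa(t)$. By M\"obius inversion, their number in $Y_t$ minus their number in $X_{e,t}$ is
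$$\sum_{\kappa(t)\subset k'\subset k}\mu([k:k'])\big(|Y_t(k')|-|X_{e,t}(k')|\big).$$
By Lemma \ref{families}, the term $k'=k$ is at least $q^L$. There are at most $q^{1/2}$ other terms, each of absolute value at most $q^{L-1/2}$. So the sum is nonnegative. Thus the closed points of $X_e$ inject into those of $Y$, preserving the image in $T$ and the degree. By (\ref{factor}), there is a continuous surjection $\wh B\to\wh{A_e}$, and every finite quotient of $A_e$ is a quotient of $B$.

Suppose that $P$ has an integer zero with $s_0=e$, and write it as $s(t)$ with $t\in T_e(\FF_p)$. Then $\nu=|X_{e,t}(\FF_p)|$ exceeds $|Y_t(\FF_p)|$. At an $\FF_p$-point lying over any $t'$, the quotient of (\ref{factor}) by $p$ and the $(D+1)$-th power of the maximal ideal is $J_{t'}$. So the product $J_t^\nu$ is a quotient of $A_e$. If it were a quotient of $B$, there would be $\nu$ distinct $\FF_p$-points of $Y$ whose local factors map onto $J_t$. By Lemma \ref{label} they would all lie over $t$, which is impossible.
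\end{proof}

\section{Comments on groups and on length}\label{sec:other}

The argument of Lemma \ref{torsor} uses little about rings. For groups, we combine it with case (c) of Lemma \ref{machine}.

\begin{proof}[Proof of Theorem \ref{groups}]
Take $A$ as in (c) and $N=A\times A$. Let $Q$ be the group of automorphisms of $N$ generated by the multiplications $\theta$ by $2$ and $\mu_i$ by $1+x_i$, and by
$$\tau(a,a')=(a,a'+a),\qquad\delta_i(a,a')=(a,a'+D_ia).$$
We have $\delta_i\mu_i=\tau\mu_i\delta_i$, and all other pairs of generators commute. So $Q$ is nilpotent of class $2$. The $\ZZ[Q]$-module $N$ is generated by $(1,0)$, and is finitely presented since $\ZZ[Q]$ is noetherian \cite{Hall1}. Its submodules are $A$-submodules, and $J^2\times J$ is a submodule for every ideal $J$. Hence the inverse limit of its finite quotient modules is $\wh A\times\wh A$.

The operators $\mu_i-1$, $\tau-1$ and $\delta_i-1$ send $(a,a')$ to $(x_ia,x_ia')$, $(0,a)$ and $(0,D_ia)$. So $\Sigma$, read on first coordinates, becomes a system $L(f)=b$ with coefficients in $\ZZ[Q]$ and right-hand sides in $N$. Add the equations $(\theta-2)f_j=0$, which hold automatically in quotients of $N$. By Lemma \ref{machine}, this system is solvable in all finite quotients of $N$ if and only if the machine does not halt.

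Let $E_b$ be the $\ZZ[Q]$-module obtained by adjoining to $N$ generators $f_j$ and the relations $L(f)=b$, and put $G_b=E_b\rtimes Q$. A relation $\theta g\theta^{-1}=g^2$ forces $g$ into the third term $\gamma_3$ of the lower central series. So $\gamma_3(G_b)=E_b$. For the same reason, the relations of $Q$ and of $E_b$ form a finite presentation of $G_b$ in the variety of groups with abelian $\gamma_3$.

Suppose that the machine does not halt. Given a surjection $\rho$ of $G_0$ onto a finite group, translate the $\rho(f_j)$ by a solution in $\rho(N)$. This gives a surjection from $G_b$, and symmetrically. So $G_0$ and $G_b$ have the same finite quotients.

Suppose that it halts. Choose a finite quotient $N'$ of $N$ with no solution. Let $Q'$ be the image of $Q$ in $\text{Aut}(N')$, and $R=N'\rtimes Q'$. Every homomorphism $G_b\to R$ maps $E_b$ into $\gamma_3(R)\subset N'$. So it consists of a homomorphism $\rho:N\rtimes Q\to R$ together with a solution of $L(f)=\rho(b)$ in $N'$, viewed as a $Q$-module through $\rho$. For each $\rho$ there are at most as many solutions as for $b=0$, and for the quotient map there are none. Hence $|\Hom(G_b,R)|<|\Hom(G_0,R)|$, and the finite quotients differ by Lemma \ref{standard}.
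\end{proof}

\begin{rem}\label{length}
The finite quotients of a finitely generated commutative ring $A$ determine its ordinal length $\sum_d\omega^d\ell_d(A)$, hence also its Cantor-Bendixson rank, which is the reduced length \cite{Cor}. Here $\ell_d(A)$ is the number of associated primes $\pp$ with $\dim A/\pp=d$, each counted with the length of the largest finite length submodule of $A_\pp$.

Indeed, by excellence, $\ell_d(\wh A_\mm)$ is the same sum restricted to $\pp\subset\mm$, with each term multiplied by the number of analytic branches of $A/\pp$ at $\mm$. This number is bounded, and equals $1$ on the normal locus. For $d\ge1$ one has $\sum_{\mm\supset\pp}|A/\mm|^{-s}\sim-\log(s-d)$ as $s\to d^+$, while the sum over a proper closed subset stays bounded \cite{Ser}. Therefore
$$\ell_d(A)=\lim_{s\to d^+}\frac{\sum_\mm\ell_d(\wh A_\mm)\,|A/\mm|^{-s}}{-\log(s-d)}\quad(d\ge1),\qquad\ell_0(A)=\sum_\mm\ell_0(\wh A_\mm).$$
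\end{rem}

\end{document}
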